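\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\def\la{\langle}
\def\ra{\rangle}
\def\a{\alpha}
\def\e{\varepsilon}
\def\R{\mathbf{R}}
\def\cC{\mathcal{C}}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\fH{\mathrm{H}}
\def\fA{\mathrm{A}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\Op{O_\prec}

\begin{document}
\title{Finite-Size Corrections, Fluctuations and Real Moments\\ of the Gardner Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Theta$ be the fraction of the sphere in $\R^N$ which stores $\a N$ random patterns with margin $k\ge0$. Shcherbina and Tirozzi proved Gardner's formula for $\log\Theta$ with an error $o(N)$. For every $\a$ below the capacity and every $\eta>0$, we reduce the error in the mean to $O(N^\eta)$. We show that $\log\Theta$ has Gaussian fluctuations of order $N^{1/2}$ around Gardner's value, with an explicit variance and a Berry--Esseen bound $O(N^{-1/2+\eta})$. We also prove the replica formula for $E\Theta^n$ for small real $n>0$. The constraints are not smoothed, and the patterns may be binary, Gaussian, or subgaussian with zero third moment.
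\end{abstract}

\section{Introduction}

A network of Ising neurons stores a pattern if the pattern is a stable fixed point of its dynamics. The stability conditions for different neurons involve different rows of the interaction matrix, so the storage problem reduces to a question about one vector. Given independent random patterns $\xi^1,\dots,\xi^p\in\R^N$ and a margin $k\ge0$, one asks for the size of
\begin{equation}\label{Theta}
\Theta_{N,p}=\int_{|\sigma|=1}\prod_{\mu=1}^p\theta(\xi^\mu\cdot\sigma-k)\,d\sigma .
\end{equation}
Here $d\sigma$ is the uniform probability measure and $\theta$ is the indicator of $[0,\infty)$. Put
\[
\fH(x)=\frac1{\sqrt{2\pi}}\int_x^\infty e^{-t^2/2}dt,\qquad
\ell(a,q)=\log\fH\Big(\frac{k-a}{\sqrt{1-q}}\Big),
\]
and write $E_qg$ for the mean of $g(a,q)$ when $a$ is a centred Gaussian variable of variance $q$. Gardner \cite{G} computed the integer moments of (\ref{Theta}) in the replica symmetric ansatz and continued them formally to the exponent zero. She predicted that $N^{-1}\log\Theta_{N,p}$ tends to
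\begin{equation}\label{F}
\cF(\a)=\min_{0\le q<1}\Big[\a E_q\ell+\frac{q}{2(1-q)}+\frac12\log(1-q)\Big]
\end{equation}
when $p/N\to\a<\a_c$, where $\a_c^{-1}=(2\pi)^{-1/2}\int_{-k}^\infty(t+k)^2e^{-t^2/2}dt$.

Shcherbina and Tirozzi \cite{ST} proved this for $\pm1$ patterns. See \cite{Tal} for another treatment and \cite{Sto} for a direct derivation of $\a_c$. The leading order is now known for much more general models. A variational formula for bounded continuous potentials on the sphere is given in \cite{OAI}; see also \cite{CM}. Smooth concave potentials are treated at all densities in \cite{CCM}, and negative margins are the subject of \cite{CE,AL}.

Less is known about the next order. The closest results are the central limit theorems of Shcherbina and Tirozzi \cite{ST2,ST3} for the order parameters and the free energy of a modified model, in which $\theta$ is smoothed on a fixed scale. Such smoothing changes $\log\Theta_{N,p}$ by an amount of order $N$, so it does not give the law of (\ref{Theta}) on the scale $N^{1/2}$. For \emph{even} constraints, limit laws were obtained by Abbe, Li and Sly \cite{ALS} and by Du, Gong, Huang and Li \cite{DGHL}. These papers work in a second moment regime, where the overlap is zero and the variance is at most logarithmic in $N$. The Gardner problem is outside that regime for every $\a>0$.

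In this paper we find the next order for the volume (\ref{Theta}) itself, for all $k\ge0$ and $0<\a<\a_c$. Informally,
\[
\log\Theta_{N,p}\approx N\cF(\a)+\sqrt{Nv(\a)}\;\mathcal N(0,1),\qquad \a=p/N,
\]
where $v$ is explicit and does not depend on the law of the patterns. We also show that the expression continued by Gardner gives the true moments of small real order. The proof does not use the first order result. It has three steps, Theorems \ref{t1}, \ref{t2} and \ref{t3}.

The first step is a statement about an arbitrary convex cone of at least exponentially small measure. We expand the fraction of the cone which survives one random constraint. This applies to (\ref{Theta}) because, for $k\ge0$, the volume is the Gaussian measure of the convex cone $\bigcap_\mu\{x:\xi^\mu\cdot x\ge k|x|\}$. The use of convexity to suppress correlations is the central idea of \cite{ST}. The leading term of the expansion is the cavity approximation of M\'ezard \cite{Mez}, proved for the smoothed model in \cite[Lemma 3]{ST} and related to Sudakov's theorem \cite{Sud}. What we add is a \emph{relative} error $N^{-1/2+\eta}$ for the discontinuous constraint, which averages to $N^{-1+\eta}$.

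The second step is the equation for the overlap. The usual cavity method removes both a pattern and a spin. We replace the removal of a spin by a balance of forces, which follows from Pr\'ekopa's theorem. This one identity locates the overlap and shows that the barycentre of the solutions is spread over all coordinates.

In the last step we add the patterns one at a time and follow $E\Theta_{N,p}^z$ for real and for imaginary $z$. For the Sherrington--Kirkpatrick model, characteristic functions were combined with the cavity method in \cite{GT}, and real moments were studied in \cite{TalLD}.

Section 2 contains the statements. They are proved in Section 3, where four lemmas are formulated as they are needed. The lemmas are proved in Section 4.

\section{Main Results}

Throughout, $k\ge0$ is fixed and the components of the patterns are i.i.d., with a law independent of $N$ which satisfies
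\begin{equation}\label{law}
E\xi_i=E\xi_i^3=0,\qquad E\xi_i^2=1,\qquad Ee^{t\xi_i}\le e^{Kt^2}\quad(t\in\R).
\end{equation}
We fix $0<\a_1<\a_0<\a_c$ and $M\ge|\cF(\a_0)|+2$. The constants $c,C>0$ may depend on these data and on exponents such as $\eta$, and $N$ is large. Since the volume can vanish, we use the notation $\log_{(MN)}X=\max\{\log X,-MN\}$ of \cite{ST}.

Following \cite{EKY}, we write $X\prec Y$, or $X=\Op(Y)$, if for all $\eta,D>0$
\[
P\{|X|>N^\eta Y\}\le N^{-D}\qquad(N\ge N_0(\eta,D)).
\]
Here $N_0$ is uniform in all varying parameters, and an undefined $X$ counts as infinite. We often use the following consequence of the Schwarz inequality: if $X\prec Y$, $Y\ge N^{-C}$ and $E|X|^2\le N^C$, then $E|X|\le CN^\eta EY$. An event is \emph{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$.

Let $\gamma$ be the standard Gaussian measure on $\R^N$ and $\sigma=\sigma(x)=x/|x|$. A closed convex cone $\cC$ is \emph{admissible} if $\gamma(\cC)\ge e^{-MN}$. We write $\la\dots\ra$ for the average with respect to $\gamma$ conditioned on $\cC$, and put $m=\la\sigma\ra$, $q=|m|^2$. For a pattern $\xi$ let
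\[
\cK(\xi)=\{x:\xi\cdot x\ge k|x|\},\qquad T=\la\theta(\xi\cdot\sigma-k)\ra .
\]
The analogues of $m,q$ for the convex cone $\cC\cap\cK(\xi)$ are denoted by $m_+,q_+$.

\begin{theorem}\label{t1}
There is $\delta>0$ such that $q\le1-\delta$ for every admissible cone. Uniformly in non-random admissible cones and unit vectors $e$,
\begin{equation}\label{t1.1}
\log T-\ell(\xi\cdot m,q)\prec N^{-1/2},\qquad e\cdot(m_+-m)\prec N^{-1},\qquad q_+-q\prec N^{-1},
\end{equation}
and, for every $\eta>0$,
\begin{equation}\label{t1.2}
E\log_{(MN)}T=E_q\ell+O\big(N^{-1+\eta}+\|m\|_\infty^2\big).
\end{equation}
\end{theorem}

To state the results on (\ref{Theta}), put $y=\partial_a\ell$ and
\begin{equation}\label{LQ}
\Lambda(z,q)=E_qe^{z\ell},\qquad
Q(z,\a,q)=q\Lambda(z,q)-\a(1-q)(1-q+zq)E_q\{e^{z\ell}y^2\}.
\end{equation}
By Lemma \ref{l:scalar} below, the minimum in (\ref{F}) is attained at a single point $q_\a$, which is a simple zero of $Q(0,\a,\cdot)$. For small $n\ge0$ let $q(n,\a)$ be the zero of $Q(n,\a,\cdot)$ near $q_\a$. Define
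\begin{align}
\varphi(n,\a)&=\Big[\a\log\Lambda(n,q)+\frac n2\log(1-q)+\frac12\log\Big(1+\frac{nq}{1-q}\Big)\Big]_{q=q(n,\a)},\label{phi}\\
v(\a)&=\Big[\a\big(E_q\ell^2-(E_q\ell)^2\big)-\frac{q^2}{2(1-q)^2}\Big]_{q=q_\a}.\label{v}
\end{align}

Let $\cC_p=\bigcap_{\mu\le p}\cK(\xi^\mu)$, so that $\Theta_{N,p}=\gamma(\cC_p)$, and let $m_{N,p}$, $q_{N,p}$ be the values of $m,q$ for $\cC_p$. For $n\ge0$ let $P^{(n)}$ be the law of the patterns reweighted by $\Theta_{N,p}^n/E\Theta_{N,p}^n$. We use the convention $0^0=1$, so that $P^{(0)}=P$.

\begin{theorem}\label{t2}
There is $n_0>0$ such that the following holds under $P^{(n)}$, uniformly in $0\le n\le n_0$ and $0\le p\le\a_0N$. The event $\Theta_{N,p}\ge e^{-(M-1)N}$ is overwhelming, and
\[
q_{N,p}-q(n,p/N)\prec N^{-1/2},\qquad \|m_{N,p}\|_\infty\prec N^{-1/2}.
\]
\end{theorem}

Our main result is the next theorem.

\begin{theorem}\label{t3}
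Let $\eta>0$ and $\a=p/N\in[\a_1,\a_0]$. Then $v(\a)>0$, and
\begin{gather}
\big|E\log_{(MN)}\Theta_{N,p}-N\cF(\a)\big|\le CN^\eta,\label{t3.1}\\
\sup_{t\in\R}\Big|P\Big\{\frac{\log\Theta_{N,p}-N\cF(\a)}{\sqrt{Nv(\a)}}>t\Big\}-\fH(t)\Big|\le CN^{-1/2+\eta},\label{t3.2}\\
\sup_{0\le n\le n_0}\big|\log E\Theta_{N,p}^n-N\varphi(n,\a)\big|\le CN^\eta.\label{t3.3}
\end{gather}
\end{theorem}

The last estimate also determines the upper large deviations near the typical value.

\begin{corollary}\label{c1}
Let $p/N\to\a\in(0,\a_c)$. For all sufficiently small $n>0$ and $t=\partial_n\varphi(n,\a)$,
\[
\lim_{N\to\infty}N^{-1}\log P\{\log\Theta_{N,p}\ge Nt\}=\varphi(n,\a)-nt .
\]
\end{corollary}

\begin{remark}
The bound $\fH(x)\le e^{-x_+^2/2}$ shows that the bracket in (\ref{F}) is at most $\frac12\log(1-q)$ when $\a=\a_c$. Hence $\cF(\a)\to-\infty$ as $\a\uparrow\a_c$. By monotonicity in $p$, $N^{-1}\log\Theta_{N,p}\to-\infty$ in probability if $p/N\to\a\ge\a_c$. Thus Theorem \ref{t3} gives the first order result of \cite{ST} on both sides of $\a_c$, for every law (\ref{law}). We make no second order claim for $k<0$ or for $p/N\to\a_c$.
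\end{remark}

\section{Proof of the Main Results}

\noindent{\it Proof of Theorem \ref{t1}.}
Put $\tau=\sigma-m$, $h=\xi\cdot\sigma$ and $a=\xi\cdot m$. Since $|\sigma|=1$,
\begin{equation}\label{tau}
|\tau|^2=1-q-2m\cdot\tau .
\end{equation}
In particular $\la|\tau|^2\ra=1-q$, so at least half of the mass of $\la\dots\ra$ lies in $\{|\tau|^2\le2(1-q)\}$. A ball of radius $r$ covers at most a fraction $(Cr)^{N-1}$ of the sphere. Therefore $e^{-MN}\le2(C\sqrt{1-q})^{N-1}$, which gives $q\le1-\delta$. We decrease $\delta$ so that also $q_{\a_0}<1-\delta$.

Under $\gamma$ conditioned on a convex set, a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $Ce^{-ct^2}$, with absolute constants \cite[Ch.~2]{Led}. Since $\cC$ is a cone, $|x|$ is independent of $\sigma$ and has the same law as under $\gamma$. Comparing $e\cdot\sigma$ with $N^{-1/2}e\cdot x$, we obtain
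\begin{equation}\label{conc}
\la\mathbf 1\{|e\cdot\tau|>t\}\ra\le Ce^{-cNt^2}\qquad(|e|=1).
\end{equation}

We first remove the high frequencies of $\theta$. Let $\kappa$ be a smooth even function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put
\[
L=\log^3N,\qquad \theta_L(t)=\frac12+\frac1{2\pi}\int\kappa(u/L)\frac{\sin ut}{u}\,du .
\]
Then $|\theta_L'|\le CL$ and $|\theta_L''|\le CL^2$.

\begin{lemma}\label{l:smooth}
Let $w$ be a non-random real function on $\R^N$ with $\int|w|d\gamma\le2$ and $\int w^2d\gamma\le4e^{2MN}$. Then
\[
E\sup_t\Big|\int w\,(\theta-\theta_L)(h-t)\,d\gamma\Big|+E\Big|\int w\,(h-k)\theta_L'(h-k)\,d\gamma\Big|\le Ce^{-cL}.
\]
\end{lemma}

To describe the low frequencies, take a non-random real function $w(\sigma)$ with $|w|\le2$ and define $c_j(w)$ by
\begin{equation}\label{gen}
\Gamma_w(z)=\big\la w\,e^{z\xi\cdot\tau-z^2(1-q)/2}\big\ra=\sum_{j\ge0}c_j(w)z^j .
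\end{equation}
Thus $c_0(w)=\la w\ra$. We write $c_j=c_j(1)$. Let $\cS$ be the class of smooth functions $g(a,q)$ on $\R\times[0,1-\delta]$ which, together with each derivative, are bounded by a polynomial in $|a|$. For a family of functions these bounds are required to be uniform. We have $0<y\le C(1+|a|)$ and
\begin{equation}\label{y}
\partial_ay=-y^2+\frac{k-a}{1-q}\,y,\qquad \big(\partial_q+\tfrac12\partial_a^2\big)e^\ell=0 .
\end{equation}
Hence $\ell$, $y$ and $g_j=e^{-\ell}\partial_a^je^\ell$ belong to $\cS$. Since $a$ is subgaussian, $g(a,q)\prec1$ for every $g\in\cS$.

\begin{lemma}\label{l:coef}
The variable $B^2=\sum_{j\ge1}N^{j/5}c_j(w)^2$ satisfies $EB^2\le C$. For fixed $j\ge1$, each moment of $c_j(w)$ is bounded uniformly in $N$, and
\begin{equation}\label{cj}
c_j(w)\prec\min\{N^{-1/2}\la w^2\ra^{1/2},\,N^{-j/10}\}.
\end{equation}
For $g\in\cS$ and fixed $j\ge1$,
\begin{equation}\label{mean}
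|Eg(a,q)-E_qg|+|E\{c_jg(a,q)\}|\le C(N^{-1}+\|m\|_\infty^2).
\end{equation}
\end{lemma}

We claim that
\begin{align}
e^{-\ell}\la w\,\theta(h-k)\ra&=\sum_{j=0}^{10}c_j(w)g_j+\Op(N^{-1}),\label{e1}\\
e^{-\ell}\la w\,\theta_L'(h-k)\ra&=\sum_{j=0}^{10}c_j(w)g_{j+1}+\Op(N^{-1}),\label{e2}\\
e^{-\ell}\la(h-k)_+\ra&=a-k+(1-q)y+\sum_{j=1}^{10}c_jg_{j-1}+\Op(N^{-1}).\label{e3}
\end{align}
Indeed, $\la we^{iuh}\ra=e^{iua-u^2(1-q)/2}\Gamma_w(iu)$. For $|u|\le2L$, the terms with $j>J$ in the series for $\Gamma_w(iu)$ contribute at most $2B(|u|N^{-1/10})^{J+1}$. Insert the series in the Fourier integral for $\theta_L$. In the terms with $j\le J$, the cutoff $\kappa$ can be removed at a cost $C_J(1+B)e^{-\delta L^2/4}$. This gives
\begin{equation}\label{abs}
E\sup_t\Big|\la w\,\theta_L(h-t)\ra-\sum_{j=0}^Jc_j(w)\,\partial_a^j\fH\Big(\frac{t-a}{\sqrt{1-q}}\Big)\Big|\le C_JN^{-J/10},
\end{equation}
and the same bound for the derivative in $t$. By Lemma \ref{l:smooth}, applied to $w\mathbf 1_\cC/\gamma(\cC)$, (\ref{abs}) also holds with $\theta$ in place of $\theta_L$. For $w=1$ we integrate this last version over $k\le t\le N$. On the overwhelming event $|\xi|\le N/2$, we get the expansion of $\la(h-k)_+\ra$, with the loss of a factor $N$ in the error.

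Now fix $D$. Outside an event of probability $N^{-D}$ we have $a^2\le C\log N$, and so
\begin{equation}\label{lower}
e^{\ell}\ge N^{-C_D}.
\end{equation}
Choose $J$ so large that, by Markov's inequality, the three absolute errors are below $N^{-C_D-1}$ outside another event of probability $N^{-D}$. Divide by $e^\ell$. The terms with $10<j\le J$ are $\Op(N^{-1})$ by (\ref{cj}). This proves (\ref{e1})--(\ref{e3}).

Let us write $X\simeq g$ if
\[
X=\hat X+\Op(N^{-1}),\qquad \hat X=g(a,q)+\sum_{j=1}^{10}c_j\tilde g_j(a,q),\qquad g,\tilde g_j\in\cS .
\]
Since $c_ic_j\prec N^{-1}$, such relations can be added and multiplied. By Lemma \ref{l:coef}, $X\simeq g$ implies that $E|\hat X|^2\le C$ and
\begin{equation}\label{rule}
X-g(a,q)\prec N^{-1/2},\qquad E\hat X=E_qg+O(N^{-1}+\|m\|_\infty^2).
\end{equation}
By (\ref{e1}), $Te^{-\ell}\simeq1$. Taylor's formula at the point $1$ now gives
\begin{equation}\label{T}
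\frac{e^\ell}{T}\simeq1,\qquad\log T\simeq\ell,\qquad T^z\simeq e^{z\ell},\qquad\frac{T^z-1}{z}\simeq\frac{e^{z\ell}-1}{z},
\end{equation}
uniformly in $0<|z|\le1$, $\Re z\ge0$. This proves (\ref{t1.2}) and the first bound in (\ref{t1.1}).

Finally, take $w=e\cdot\tau$. Then $c_0(w)=0$, and $c_j(w)\prec N^{-1}$ by (\ref{conc}) and (\ref{cj}). Hence
\begin{equation}\label{small}
T^{-1}\la(e\cdot\tau)\theta(h-k)\ra\prec N^{-1},\qquad T^{-1}\la(e\cdot\tau)\theta_L'(h-k)\ra\prec N^{-1}.
\end{equation}
The first expression equals $e\cdot(m_+-m)$. Summing over a basis gives $|m_+-m|^2\prec N^{-1}$. Therefore $q_+-q=2m\cdot(m_+-m)+|m_+-m|^2\prec N^{-1}$. \qed

\bigskip
\noindent{\it Proof of Theorem \ref{t2}.}
We begin with the properties of the limiting equations. Put
\[
G(a,q)=y\,\big(a+(1-q)y-kq\big).
\]

\begin{lemma}\label{l:scalar}
\begin{enumerate}
\item[(i)] $\Lambda$ and $Q$ are analytic in $z$ near $0$ and smooth in $q\in[0,1-\delta]$, and $Q(z,\a,q)=E_q\{e^{z\ell}(q-\a G)\}$.
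\item[(ii)] For $0\le\a<\a_c$ the minimiser $q_\a$ in (\ref{F}) is unique and is a simple zero of $Q(0,\a,\cdot)$. Moreover, $\cF(0)=v(0)=0$, $\cF'(\a)=E_{q_\a}\ell$, and $v'(\a)>0$ for $\a>0$.
\item[(iii)] If $n_0$ is small, then $q(n,\a)$ is a smooth function from $[0,n_0]\times[0,\a_0]$ to $[0,1-\delta]$, and
\begin{equation}\label{stab}
(q-q(n,\a))\,Q(n,\a,q)\ge c\,(q-q(n,\a))^2\qquad(0\le q\le1-\delta).
\end{equation}
Also $\varphi(n,0)=0$ and
\begin{equation}\label{dphi}
\partial_\a\varphi(n,\a)=\log\Lambda(n,q(n,\a))=n\cF'(\a)+\tfrac12n^2v'(\a)+O(n^3).
\end{equation}
\end{enumerate}
\end{lemma}

\smallskip\noindent{\it The balance of forces.}
In the setting of Theorem \ref{t1}, define the force exerted by the new constraint as
\[
F=T^{-1}\la(\xi-k\sigma)\,\theta_L'(h-k)\ra .
\]

\begin{lemma}\label{l:force}
Let $\e=e^{-\log^2N}$. Uniformly in admissible cones and unit vectors $e$,
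\[
\frac1\e\log\frac{\gamma(\cC\cap(\cK(\xi)-\e e))}{\gamma(\cC\cap\cK(\xi))}=\la|x|^{-1}\ra\,e\cdot F+\Op(N^{-10}).
\]
\end{lemma}

Write $F=Y(\xi-km)-k\rho$, where $Y=T^{-1}\la\theta_L'(h-k)\ra$ and $\rho=T^{-1}\la\tau\theta_L'(h-k)\ra$. By (\ref{e2}), (\ref{e3}) and (\ref{T}),
\[
Y\simeq y,\qquad \xi\cdot m_+=k+T^{-1}\la(h-k)_+\ra\simeq a+(1-q)y .
\]
By (\ref{small}), the quantities $\rho_1$, $m\cdot\rho$, $(m_+-m)\cdot\rho$ and $m\cdot m_+-q$ are all $\Op(N^{-1})$. Thus
\begin{equation}\label{Fexp}
F_1=y\,(\xi_1-km_1)+\Op(N^{-1/2}),\qquad m_+\cdot F\simeq G .
\end{equation}
We denote by $\hat G$ the main part $\hat X$ in the second relation.

Now take $\cC=\cC_p$ and $\xi=\xi^{p+1}$, and put $\a=p/N$, $W_p=\log\Theta_{N,p}$. Under $P^{(n)}$ the pattern $\xi$ keeps its law and is independent of $\cC$. So all the estimates above hold under $P^{(n)}$ on the event that $\cC$ is admissible. We write $E_\xi$ for the average over $\xi$ alone. Define a positive measure $P^+$ by
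\[
E^+X=E^{(n)}\{T^nX\}=E\{\Theta_{N,p+1}^nX\}/E\Theta_{N,p}^n .
\]
It is dominated by $P^{(n)}$ and invariant under permutations of the $p+1$ patterns. Let $F^\mu$ be the force obtained when $\xi^\mu$ plays the role of the new pattern. If $\cC_{p+1}$ is admissible, so is every cone obtained by omitting one pattern. On this event, Lemma \ref{l:force} and (\ref{Fexp}) therefore hold under $P^+$ for all $\mu$ simultaneously.

By Pr\'ekopa's theorem \cite{Pre}, marginals of log-concave functions are log-concave. Hence
\[
\mathcal G(b_1,\dots,b_{p+1})=\log\gamma\Big(\bigcap_{\mu}(\cK(\xi^\mu)-b_\mu)\Big)-W_{p+1}
\]
is a concave function of the vectors $b_\mu\in\R^N$. The function $b\mapsto\mathcal G(b,\dots,b)$ vanishes at $0$. Its gradient there is the Gaussian barycentre of $\cC_{p+1}$, which equals $\la|x|\ra m_+$. Jensen's inequality and the tangent bound give
\[
\sum_{\mu}\mathcal G(0,\dots,0,\underset{\mu}{b},0,\dots,0)\le(p+1)\,\mathcal G\Big(\frac b{p+1},\dots,\frac b{p+1}\Big)\le\la|x|\ra\,b\cdot m_+ .
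\]
Take $b=\pm\e e_i$ for all coordinate vectors $e_i$. Use Lemma \ref{l:force} and the identity $\la|x|\ra=(N-1)\la|x|^{-1}\ra$ for the $\chi$ distribution. The two signs give opposite inequalities. So, under $P^+$ and on the event that $\cC_{p+1}$ is admissible,
\begin{equation}\label{balance}
\Big|(N-1)m_+-\sum_{\mu=1}^{p+1}F^\mu\Big|\prec N^{-5}.
\end{equation}

Let $\Psi$ be a symmetric function of the $p+1$ patterns, with $|\Psi|\le1$, which vanishes unless $\cC_{p+1}$ is admissible. Take the first coordinate of the vector in (\ref{balance}), or its scalar product with $m_+$. Replace each summand by its main part from (\ref{Fexp}), multiply by $\Psi$ and integrate. By symmetry all $\mu$ contribute equally. Then use (\ref{t1.1}) to replace $m_{+,1},q_+$ by $m_1,q$. For all $\eta,D>0$ we obtain
\begin{align}
\big|E^+\{\Psi\,(m_1-\a y(\xi_1-km_1))\}\big|&\le CN^{-1/2+\eta}E^+|\Psi|+CN^{-D},\label{B1}\\
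\big|E^+\{\Psi\,(q-\a\hat G)\}\big|&\le CN^{-1+\eta}E^+|\Psi|+CN^{-D}.\label{B2}
\end{align}

\smallskip\noindent{\it Estimates with a cutoff.}
We do not yet know that $\cC_p$ is likely to be admissible. Put $\chi=\min\{1,(M+W_p/N)_+\}$, and define $\chi_+$ in the same way from $W_{p+1}$. Both vanish if $\cC_p$ is not admissible. By (\ref{t1.1}), $\chi_+-\chi\prec N^{-1}$.

Let $U=\chi m_1$, $U_+=\chi_+m_{+,1}$ and $S=|U|+N^{-1/2}$. For an integer $r\ge1$ take $\Psi=\chi_+U_+^{2r-1}$. By (\ref{t1.1}),
\begin{equation}\label{Psi}
T^n\Psi=e^{n\ell}\chi U^{2r-1}+\Op(N^{-1/2}S^{2r-1}).
\end{equation}
So (\ref{B1}) gives
\begin{equation}\label{U}
E^{(n)}\Big\{\chi^2U^{2r-2}\,E_\xi\big\{e^{n\ell}\big((1+\a ky)m_1^2-\a y\,m_1\xi_1\big)\big\}\Big\}\le CN^{-1/2+\eta}E^{(n)}S^{2r-1}.
\end{equation}
Here $ky\ge0$ and $E_\xi e^{n\ell}\ge1-Cn$. Since $\ell$ is concave in $a$, the function $g=ye^{n\ell}$ satisfies $\partial_ag\le ny^2$. The variable $a-m_1\xi_1$ is independent of $\xi_1$, and therefore
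\[
E_\xi\{m_1\xi_1g(a,q)\}=m_1^2\int_0^1E_\xi\{\xi_1^2\,\partial_ag(a-tm_1\xi_1,q)\}dt\le Cnm_1^2 .
\]
For small $n_0$ the left side of (\ref{U}) is thus at least $\frac12E^{(n)}U^{2r}$. By H\"older's inequality the $L^{2r}$ norm of $U$ is $O(N^{-1/2+\eta})$. Since $r$ is arbitrary and the same argument applies to every coordinate,
\begin{equation}\label{deloc}
\chi\|m\|_\infty\prec N^{-1/2}.
\end{equation}

Repeat the argument with $U=\chi(q-q(n,\a))$ and $U_+=\chi_+(q_+-q(n,\a))$. Relation (\ref{Psi}) still holds. From (\ref{B2}), (\ref{mean}), (\ref{deloc}) and Lemma \ref{l:scalar}(i) we get
\[
E^{(n)}\{\chi U^{2r-1}Q(n,\a,q)\}\le CN^{-1/2+\eta}E^{(n)}S^{2r-1}.
\]
By (\ref{stab}) the left side is at least $cE^{(n)}U^{2r}$. Hence
\begin{equation}\label{overlap}
\chi\,(q-q(n,\a))\prec N^{-1/2}.
\end{equation}

\smallskip\noindent{\it Removal of the cutoff.}
First let $n=0$, and let $p_*$ be the first index $j$ with $W_j<-(M-1)N$. For $j<p_*$ the cutoff at step $j$ equals $1$. On this event put $\ell_j=\ell(\xi^{j+1}\cdot m_{N,j},q_{N,j})$, and let $\bar\ell_j$ be its average over $\xi^{j+1}$. By (\ref{t1.1}), (\ref{mean}), (\ref{deloc}) and (\ref{overlap}), for $j\le\a_0N$ we have on the same event
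\[
W_{j+1}-W_j=\ell_j+\Op(N^{-1/2}),\qquad\bar\ell_j=\cF'(j/N)+\Op(N^{-1/2}).
\]
The variables $\mathbf 1\{j<p_*\}(\ell_j-\bar\ell_j)$ are martingale differences with bounded moments of every order. By Burkholder's inequality their sum over $j<p$ is $\Op(N^{1/2})$. With $p'=\min\{p,p_*\}$, we conclude that
\[
W_{p'}=N\cF(p'/N)+\Op(N^{1/2}).
\]
Since $\cF\ge2-M$ on $[0,\a_0]$, the event $p_*>p$ is overwhelming.

For $n>0$ the weight $\Theta_{N,p}^n$ is increasing in $W_p$, so $P^{(n)}\{\chi<1\}\le P\{\chi<1\}/P\{\chi=1\}$. Thus $\chi=1$ is overwhelming under $P^{(n)}$ too. Now (\ref{deloc}) and (\ref{overlap}) finish the proof. \qed

\bigskip
\noindent{\it Proof of Theorem \ref{t3}.}
We keep the notation of the previous proof, and at first allow any $\a=p/N\le\a_0$. By Theorem \ref{t2}, the error in the second part of (\ref{rule}) is now $\Op(N^{-1})$, and $\chi_+=1+\Op(N^{-1})$. On the negligible event that $\cC_p$ is not admissible, we set $q=0$.

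\smallskip\noindent{\it Real exponents.}
Apply (\ref{B2}) with $\Psi=\chi_+$. By (\ref{T}), $T^n(q-\a\hat G)\simeq e^{n\ell}(q-\a G)$ and $T^n\simeq e^{n\ell}$. Therefore
\[
E^{(n)}Q(n,\a,q)=O(N^{-1+\eta}),\qquad E^{(n)}T^n=E^{(n)}\Lambda(n,q)+O(N^{-1+\eta}).
\]
Expand both expressions at $q(n,\a)$. The quadratic remainders have mean $O(N^{-1+\eta})$ by Theorem \ref{t2}. By (\ref{stab}), $\partial_qQ\ge c$ at this point, so the first relation gives $E^{(n)}q=q(n,\a)+O(N^{-1+\eta})$. The second then gives
\[
\frac{E\Theta_{N,p+1}^n}{E\Theta_{N,p}^n}=\Lambda(n,q(n,p/N))+O(N^{-1+\eta}).
\]
Here $\Lambda\ge c$. Taking logarithms, summing over the patterns and using (\ref{dphi}), we get (\ref{t3.3}).

\smallskip\noindent{\it Imaginary exponents.}
Let $n=0$ and $z=ib$, where $0<|b|\le b_0$ and $b_0$ is a small constant. Put
\[
\omega_p=\exp\{z\log_{(MN)}\Theta_{N,p}\},\qquad\psi_p=E\omega_p .
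\]
On an overwhelming event $\omega_{p+1}=\omega_pT^z$, and always $|\omega_{p+1}-\omega_p|\le|b|MN$. Relation (\ref{B2}) with $\Psi=\chi_+\omega_{p+1}$, together with (\ref{T}) and (\ref{rule}), gives
\[
E\{\omega_pQ(z,\a,q)\}=O(N^{-1+\eta}),\qquad\psi_{p+1}=E\{\omega_p\Lambda(z,q)\}+O(|b|N^{-1+\eta}).
\]
The factor $|b|$ comes from the last relation in (\ref{T}). Expand at $q_\a$, and use the first relation to eliminate $E\{\omega_p(q-q_\a)\}$ from the second. We have $|\partial_qQ(z,\a,q_\a)|\ge c$. The derivatives of $\Lambda$ in $q$ are $O(|z|)$, because $\Lambda(0,q)=1$. Hence
\begin{equation}\label{rec}
\psi_{p+1}=\lambda(z,p/N)\,\psi_p+O(|b|N^{-1+\eta}),\qquad
\lambda(z,\a)=\Big[\Lambda-\frac{Q\,\partial_q\Lambda}{\partial_qQ}\Big]_{q=q_\a}.
\end{equation}

The function $\lambda$ is analytic in a disc around $z=0$, uniformly in $\a\le\a_0$. For small real $n\ge0$ we have $q(n,\a)-q_\a=-(Q/\partial_qQ)(n,\a,q_\a)+O(n^2)$, and this is $O(n)$. It follows that $\lambda(n,\a)=\Lambda(n,q(n,\a))+O(n^3)$. So (\ref{dphi}) identifies the first Taylor coefficients:
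\begin{equation}\label{lam}
\log\lambda(ib,\a)=ib\cF'(\a)-\tfrac12b^2v'(\a)+O(|b|^3).
\end{equation}

Now let $\a=p/N\ge\a_1$. By Lemma \ref{l:scalar}(ii), $v'\ge0$ everywhere and $v'\ge c$ on $[\a_1/3,\a_0]$. For any $l<p$, the latter interval contains at least half of the points $j/N$ with $l\le j<p$. For small $b_0$ this gives
\[
\prod_{j=l}^{p-1}|\lambda(ib,j/N)|\le e^{-cb^2(p-l)} .
\]
Iterate (\ref{rec}) from $\psi_0=1$, and sum (\ref{lam}) over the points $j/N$. The result is
\begin{equation}\label{char}
\big|\psi_p-e^{ibN\cF(\a)-b^2Nv(\a)/2}\big|\le C(|b|+N|b|^3)e^{-cNb^2}+C|b|N^{-1+\eta}\min\{N,b^{-2}\}.
\end{equation}
Dividing by $|b|$ and letting $b\to0$ proves (\ref{t3.1}).

We recall Esseen's inequality \cite[Ch.~V]{Pet}. Let $F_1$ be bounded and nondecreasing, and let $F_2$ be differentiable and of bounded variation, with the same limits at $\pm\infty$. If $f_1,f_2$ are their Fourier--Stieltjes transforms, then for every $R>0$
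\begin{equation}\label{Esseen}
\sup|F_1-F_2|\le C\int_{-R}^R\frac{|f_1(u)-f_2(u)|}{|u|}\,du+\frac CR\sup|F_2'| .
\end{equation}
Apply it with $R=b_0$ to the law of $\log_{(MN)}\Theta_{N,p}$ and the normal law with mean $N\cF(\a)$ and variance $Nv(\a)$. By (\ref{char}) the integral is $O(N^{-1/2+\eta})$. The last term is $O(N^{-1/2})$, since $v(\a)\ge v(\a_1)>0$. The truncation of the logarithm is inactive on an overwhelming event, so (\ref{t3.2}) follows. \qed

\bigskip
\noindent{\it Proof of Corollary \ref{c1}.}
The upper bound is Markov's inequality combined with (\ref{t3.3}). By (\ref{dphi}), $\partial_n^2\varphi(0,\a)=v(\a)>0$. So for small $n'>n$ we have $t'=\partial_n\varphi(n',\a)>t$. Apply (\ref{t3.3}) and Markov's inequality with exponents on both sides of $n'$. This shows that $W_p/N\to t'$ in $P^{(n')}$-probability. Returning to the measure $P$, we get $P\{W_p\ge Nt\}\ge\exp\{N(\varphi(n',\a)-n't')-o(N)\}$. Let $n'\downarrow n$. \qed

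\section{Auxiliary Results}

\noindent{\it Proof of Lemma \ref{l:smooth}.}
We may assume that $w\ge0$. Put $\hat w(u)=\int we^{iuh}d\gamma$. It is enough to show that
\begin{equation}\label{four}
E|\hat w(u)|^2\le Ce^{-cL}\qquad(|u|\ge L).
\end{equation}
Indeed, replacing $\theta$ by $\theta_L$ multiplies $\hat w(u)$ by $\kappa(u/L)$, so the first bound then follows from (\ref{Esseen}) with $R=e^L$. The second follows because the Fourier transform of $t\theta_L'(t)$ is $O(1/L)$ and is supported in $L\le|u|\le2L$.

We symmetrise as in \cite{Hal}. Let $\zeta$ be the difference of two independent copies of $\xi_1$. Since $E\zeta^2=2$, we have $p_0=P\{|\zeta|\ge1\}>0$. Also $|Ee^{it\xi_1}|^2=1-2E\sin^2(t\zeta/2)$. Put $S(t)=\sum_i\sin^2(t(\sigma_i-\sigma_i'))$. By Jensen's inequality,
\begin{equation}\label{sym}
|Ee^{iu\xi\cdot(\sigma-\sigma')}|\le e^{-ES(u\zeta/2)}\le E\big\{e^{-p_0S(u\zeta/2)}\,\big|\,|\zeta|\ge1\big\}.
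\end{equation}

Fix $\sigma'$ and $|t|\ge L/2$. If $S(t)\le L$, then at least $l=\lfloor N/2\rfloor$ of its terms are at most $2L/N$. For uniform $\sigma$, any $l$ coordinates of $N^{1/2}\sigma$ have the joint density
\[
\frac{\Gamma(N/2)}{(\pi N)^{l/2}\Gamma((N-l)/2)}\Big(1-\frac{|s|^2}{N}\Big)_+^{(N-l-2)/2}\le e^{-|s|^2/5},\qquad s\in\R^l .
\]
The condition on one term confines $s_i$ to intervals of length $C\sqrt L/|t|$, repeated with period $\pi\sqrt N/|t|$. The integral of $e^{-s_i^2/5}$ over this set is at most $C(\sqrt L/|t|+\sqrt{L/N})\le CL^{-1/2}$. Therefore
\[
(\gamma\otimes\gamma)\{S(t)\le L\}\le2^N(CL^{-1/2})^l,
\]
which decays faster than any exponential in $N$. By the Schwarz inequality,
\[
\iint w(x)w(x')e^{-p_0S(t)}d\gamma\,d\gamma\le4e^{-p_0L}+4e^{2MN}\big(2^N(CL^{-1/2})^l\big)^{1/2}\le5e^{-p_0L}.
\]
Together with (\ref{sym}) this proves (\ref{four}). \qed

\bigskip
\noindent{\it Proof of Lemma \ref{l:coef}.}
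Let $1\le|z|\le N^{1/10}$ and $e_z(\tau)=e^{z\xi\cdot\tau-z^2(1-q)/2}$. Denoting a second replica by a prime, we have
\[
E|\Gamma_w(z)-\la w\ra|^2=\la ww'R_z\ra,\qquad R_z=E\{(e_z(\tau)-1)(e_{\bar z}(\tau')-1)\}.
\]
Let $\Delta$ be the largest of $\|\tau\|_\infty$, $\|\tau'\|_\infty$, $|m\cdot\tau|$, $|m\cdot\tau'|$ and $|\tau\cdot\tau'|$. By (\ref{conc}), the set $\{\Delta>t\}$ has measure at most $CNe^{-cNt^2}$. In particular $\la\Delta^4\ra^{1/2}\le CN^{-1}\log N$.

By (\ref{law}), $\log Ee^{s\xi_1}=s^2/2+O(|s|^4)$ for small complex $s$. If $\Delta\le N^{-3/10}$, this and (\ref{tau}) give
\[
E\{e_z(\tau)e_{\bar z}(\tau')\}=\exp\{-z^2m\cdot\tau-\bar z^2m\cdot\tau'+|z|^2\tau\cdot\tau'+O(|z|^4\Delta^2)\}
\]
and $Ee_z(\tau)=\exp\{-z^2m\cdot\tau+O(|z|^4\Delta^2)\}$. Since $|z|^2\Delta\le N^{-1/10}$, we can expand the exponentials, and we find
\[
R_z=|z|^2\tau\cdot\tau'+O(|z|^4\Delta^2).
\]
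The set $\{\Delta>N^{-3/10}\}$ has measure at most $Ce^{-cN^{2/5}}$, and on it $|R_z|\le Ce^{CN^{1/5}}$. Moreover,
\[
\la ww'\tau\cdot\tau'\ra=\sup_{|e|=1}\la w\,e\cdot\tau\ra^2\le C\la w^2\ra/N .
\]
The Schwarz inequality, followed by Parseval's identity on the circle $|z|=r$, now gives
\[
\sum_{j\ge1}r^{2j}Ec_j(w)^2\le C\la w^2\ra\,r^4N^{-1}\log N\qquad(1\le r\le N^{1/10}).
\]
The two extreme values of $r$ give $EB^2\le C$ and the $L^2$ form of (\ref{cj}).

To pass to higher moments, note that $c_j(w)$ is a polynomial of degree at most $j$ in $\xi$. Every such polynomial $X$ satisfies $EX^4\le B_j(EX^2)^2$, with $B_j$ independent of $N$. We recall the standard induction on $j$ and $N$ (cf.\ \cite{MOO}). Expand $X$ in the orthonormal polynomials of $\xi_N$, and write $X=X_0+X_1$, where $X_0$ is the constant term. The coefficients in $X_1$ have degree less than $j$, so $\|X_1\|_4^2\le C_j\|X_1\|_2^2$. Since $EX_0^3X_1=0$,
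\[
EX^4\le EX_0^4+8EX_0^2X_1^2+3EX_1^4,
\]
and the induction closes with $B_j=16C_j^2$. Applying the inequality to powers of $X$, we get $\|X\|_r\le C_{j,r}\|X\|_2$ for every $r$. This proves (\ref{cj}) and the moment bounds.

It remains to prove (\ref{mean}). We have $c_j=\la P_j(\xi\cdot\tau)\ra$, where $\sum_jP_j(s)z^j=e^{zs-z^2(1-q)/2}$. Fix $\sigma$ and $j\ge0$, and put $f(a,s)=g(a,q)P_j(s)$. In $Ef(\xi\cdot m,\xi\cdot\tau)$, replace the $\xi_i$ one at a time by standard Gaussian variables, as in Lindeberg's method. Three moments agree, and the derivatives of $f$ grow polynomially. So the total error is at most $C\sum_i(m_i^4+\tau_i^4)$. By (\ref{conc}), its average over $\sigma$ is $O(\|m\|_\infty^2+N^{-1})$. The case $j=0$ gives the first bound in (\ref{mean}).

Let $j\ge1$. By (\ref{tau}), the resulting Gaussian pair has the covariance matrix
\[
\begin{pmatrix}q&t\\t&1-q-2t\end{pmatrix},\qquad t=m\cdot\tau .
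\]
This matrix is nonnegative on the whole segment from $0$ to $t$. Differentiation of the Gaussian mean along the segment replaces $f$ by $(\partial_a\partial_s-\partial_s^2)f$. At $t=0$ the mean of $f$ is zero. Hence it equals $C't+O(t^2)$, where $C'$ does not depend on $\sigma$. Since $\la m\cdot\tau\ra=0$ and $\la(m\cdot\tau)^2\ra\le C/N$, the second bound follows. \qed

\bigskip
\noindent{\it Proof of Lemma \ref{l:scalar}.}
(i) The regularity follows from $|\ell|\le C(1+a^2)$ and from the rule $\frac d{dq}E_qg=E_q(\partial_q+\frac12\partial_a^2)g$. Gaussian integration by parts and (\ref{y}) give
\[
E_q\{e^{z\ell}ay\}=qE_q\Big\{e^{z\ell}\Big((z-1)y^2+\frac{k-a}{1-q}\,y\Big)\Big\}.
\]
After rearranging, $E_q\{e^{z\ell}(a-kq)y\}=q(1-q)(z-1)E_q\{e^{z\ell}y^2\}$. This is equivalent to the stated formula for $Q$. The same rule and (\ref{y}) also give
\begin{equation}\label{dL}
\partial_q\Lambda(z,q)=\tfrac12z(z-1)E_q\{e^{z\ell}y^2\}.
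\end{equation}
Comparing the coefficients of $z$ and $z^2$, we get
\begin{equation}\label{dvar}
\frac d{dq}E_q\ell=-\tfrac12E_qy^2,\qquad\frac d{dq}\Var_q\ell=E_qy^2-\Cov_q(\ell,y^2).
\end{equation}

(ii) Put $f=-\log\fH$ and $\fA=f'$. We use the classical facts
\[
\fA(x)>\max\{0,x\},\qquad\fA'=\fA\,(\fA-x)\in(0,1),\qquad\fA''>0
\]
(see \cite{Sam}). Let $s=q/(1-q)$, and let $X$ be Gaussian with mean $k\sqrt{1+s}$ and variance $s$. Under $E_q$, the pair $(-\ell,(1-q)y^2)$ has the law of $(f(X),\fA^2(X))$. With $\beta(s)=E\fA^2(X)$ we have
\[
Q(0,\a,q)=(1-q)(s-\a\beta(s)).
\]
By (\ref{dvar}), the derivative of the bracket in (\ref{F}) is $Q(0,\a,q)/(2(1-q)^2)$. As in \cite{ST}, the inequality $x\fA'(x)<\fA(x)$ gives
\[
s\beta'(s)=E\Big\{\fA(X)\fA'(X)\Big(X-\frac k{\sqrt{1+s}}\Big)\Big\}<\beta(s).
\]
Thus $\beta(s)/s$ decreases strictly, from $\infty$ to $1/\a_c$. For $0\le\a<\a_c$ it follows that $Q(0,\a,\cdot)$ has exactly one zero $q_\a$ in $[0,1)$, and that $\partial_qQ>0$ there. So $q_\a$ is the minimiser, it is smooth in $\a$, $q_0=0$ and $q_\a'>0$. This gives $\cF(0)=v(0)=0$ and the formula for $\cF'$.

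At $q=q_\a$ we have $\a E_qy^2=q/(1-q)^2$. So (\ref{v}) and (\ref{dvar}) yield
\[
v'(\a)=\Var_q\ell+\frac{\a q_\a'}{1-q}\Big[\Cov\big(f(X),\fA^2(X)\big)-sE\fA^2(X)\Big].
\]
The first term is positive for $\a>0$. Let us show that the bracket is nonnegative. Let $X_r$ be a copy of $X$, jointly Gaussian with $X$ and with correlation $r$. Since $\fA$ is convex and increasing and $EX\ge0$, we have $E\{\fA(X_r)\,|\,X\}\ge\fA(rX)$. Put $d(x)=\fA(x)-x>0$, so that $(\fA^2)'=2\fA^2d$. The Gaussian covariance formula gives
\[
\Cov(f(X),\fA^2(X))=s\int_0^1E\{\fA(X_r)\,(\fA^2)'(X)\}dr\ge sE\Big\{\fA^2(X)\,2d(X)\,\frac{f(X)-f(0)}X\Big\}.
\]
Using $d'=\fA d-1$, we compute
\[
\Big(2f(x)-2f(0)-\frac x{d(x)}\Big)'=\frac{\fA\,(2d^2+xd-1)}{d^2}=\frac{\fA''}{d^2}>0 .
\]
So the function in parentheses has the sign of $x$. This means that $2d(x)(f(x)-f(0))/x\ge1$, which proves the claim.

(iii) By compactness there are $r,c>0$ with the following property for $\a\le\a_0$ and $q\in[0,1-\delta]$. If $|q-q_\a|\le r$, then $\partial_qQ(0,\a,q)\ge c$. If $|q-q_\a|\ge r$, then $\operatorname{sign}(q-q_\a)Q(0,\a,q)\ge c$. For small $n$ both bounds persist with $c/2$ in place of $c$. Also $Q(n,\a,0)\le0$. Hence there is exactly one zero in $[0,1-\delta]$, and (\ref{stab}) holds. The zero is smooth by the implicit function theorem. Since $q(n,0)=0$, we have $\varphi(n,0)=0$.

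By (\ref{dL}), the $q$-derivative of the bracket in (\ref{phi}) equals
\[
\frac{n(1-n)\,Q(n,\a,q)}{2(1-q)(1-q+nq)\Lambda(n,q)} .
\]
It vanishes at $q(n,\a)$, which gives the first equality in (\ref{dphi}). Now expand the bracket in (\ref{phi}) in powers of $n$ at fixed $q$. The coefficient of $n$ is the bracket in (\ref{F}), and the coefficient of $n^2/2$ is the bracket in (\ref{v}). The former is stationary at $q_\a$, and $q(n,\a)-q_\a=O(n)$. Hence $\varphi=n\cF+n^2v/2+O(n^3)$. Since $\varphi$ is jointly smooth, this expansion can be differentiated in $\a$. \qed

\bigskip
\noindent{\it Proof of Lemma \ref{l:force}.}
Put $T_\e=\la\theta(\xi\cdot\sigma(x+\e e)-k)\ra$, so that the ratio in the lemma is $T_\e/T$. After a shift of the variable, $T_\e=\int w\,\theta(h-k)d\gamma$, where
\[
w(x)=\gamma(\cC)^{-1}\mathbf 1_\cC(x-\e e)\,e^{\e e\cdot x-\e^2/2}.
\]
This function satisfies the conditions of Lemma \ref{l:smooth}, and $e^{-cL}\le\e^2$ for large $N$. So in both $T_\e$ and $T$ we may replace $\theta$ by $\theta_L$, with an error $\Op(\e^2)$. Next,
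\[
|\sigma(x+\e e)-\sigma|\le\frac{2\e}{|x|},\qquad
\Big|\sigma(x+\e e)-\sigma-\frac\e{|x|}\big(e-(e\cdot\sigma)\sigma\big)\Big|\le\frac{C\e^2}{|x|^2}.
\]
Recall that $|x|$ is independent of $\sigma$, that $\la|x|^{-2}\ra=1/(N-2)$ and that $|\xi|^2\prec N$. Taylor's formula for $\theta_L$ gives
\[
T_\e-T=\e\la|x|^{-1}\ra\,\big\la(\xi\cdot e-h\,e\cdot\sigma)\theta_L'(h-k)\big\ra+\Op(\e^2).
\]
By the second bound of Lemma \ref{l:smooth}, the factor $h$ in front of $e\cdot\sigma$ may be replaced by $k$. Thus $T_\e-T=\e\la|x|^{-1}\ra T\,e\cdot F+\Op(\e^2)$, and $T_\e-T\prec\e$. By (\ref{lower}) and (\ref{T}), $T^{-1}\prec\e^{-1/4}$. Therefore
\[
\log(T_\e/T)=\e\la|x|^{-1}\ra\,e\cdot F+\Op(\e^{3/2}).
\]
Since $\e^{1/2}\le N^{-10}$ for large $N$, the lemma follows. \qed

\begin{thebibliography}{99}
\bibitem{ALS} Abbe, E., Li, S., Sly, A.: Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron. In: Proc. 62nd IEEE FOCS, 327--338 (2022)
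\bibitem{AL} Aronow, P.M., Lopatto, P.: The negative spherical perceptron: capacity, isostatic jamming, and full replica symmetry breaking. Preprint
\bibitem{CCM} Camilli, F., Contucci, P., Mingione, E.: The replica-symmetric formula for the Shcherbina--Tirozzi model. arXiv:2612.04291
\bibitem{CE} Chen, A.Y., El Alaoui, A.: How abundant are good interpolators? arXiv:2606.06469
\bibitem{CM} Chen, H.-B., Mourrat, J.-C.: On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870
\bibitem{DGHL} Du, H., Gong, S., Huang, B., Li, Z.: Free energy fluctuations of symmetric perceptron models up to and including criticality. arXiv:2610.31736
\bibitem{EKY} Erd\H{o}s, L., Knowles, A., Yau, H.-T.: Averaging fluctuations in resolvents of random band matrices. Ann. Henri Poincar\'e {\bf 14}, 1837--1926 (2013)
\bibitem{G} Gardner, E.: The space of interactions in neural network models. J. Phys. A {\bf 21}, 257--270 (1988)
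\bibitem{GT} Guerra, F., Toninelli, F.L.: Central limit theorem for fluctuations in the high temperature region of the Sherrington--Kirkpatrick spin glass model. J. Math. Phys. {\bf 43}, 6224--6237 (2002)
\bibitem{Hal} Hal\'asz, G.: Estimates for the concentration function of combinatorial number theory and probability. Period. Math. Hungar. {\bf 8}, 197--211 (1977)
\bibitem{Led} Ledoux, M.: The Concentration of Measure Phenomenon. AMS, 2001
\bibitem{Mez} M\'ezard, M.: The space of interactions in neural networks: Gardner's computation with the cavity method. J. Phys. A {\bf 22}, 2181--2190 (1989)
\bibitem{MOO} Mossel, E., O'Donnell, R., Oleszkiewicz, K.: Noise stability of functions with low influences: invariance and optimality. Ann. Math. {\bf 171}, 295--341 (2010)
\bibitem{OAI} OpenAI: The free energy of the spherical random perceptron. Preprint, github.com/openai/math (2026)
\bibitem{Pet} Petrov, V.V.: Sums of Independent Random Variables. Springer, 1975
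\bibitem{Pre} Pr\'ekopa, A.: On logarithmic concave measures and functions. Acta Sci. Math. (Szeged) {\bf 34}, 335--343 (1973)
\bibitem{Sam} Sampford, M.R.: Some inequalities on Mill's ratio and related functions. Ann. Math. Statist. {\bf 24}, 130--132 (1953)
\bibitem{ST} Shcherbina, M., Tirozzi, B.: Rigorous solution of the Gardner problem. Commun. Math. Phys. {\bf 234}, 383--422 (2003)
\bibitem{ST2} Shcherbina, M., Tirozzi, B.: Central limit theorems for order parameters of the Gardner problem. Markov Process. Related Fields {\bf 9} (2003)
\bibitem{ST3} Shcherbina, M., Tirozzi, B.: Central limit theorem for the free energy of the modified Gardner model. Markov Process. Related Fields {\bf 11}, 133--144 (2005)
\bibitem{Sto} Stojnic, M.: Another look at the Gardner problem. arXiv:1306.3979
\bibitem{Sud} Sudakov, V.N.: Typical distributions of linear functionals in finite-dimensional spaces of high dimension. Dokl. Akad. Nauk SSSR {\bf 243}, 1402--1405 (1978)
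\bibitem{TalLD} Talagrand, M.: Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. J. Stat. Phys. {\bf 126}, 837--894 (2007)
\bibitem{Tal} Talagrand, M.: Mean Field Models for Spin Glasses, Vols. I and II. Springer, 2011
\end{thebibliography}
\end{document}
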